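# Navier–Stokes solutions bounded in $L^d$: uniqueness for $d=3$, non-uniqueness for $d=2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lions and Masmoudi proved that mild solutions of the Navier–Stokes equations are unique in $L^\infty(0,T;L^d(\mathbb R^d))$ for $d\ge4$. We settle the two remaining dimensions. For $d=3$ uniqueness holds, with no assumption of time continuity, smallness or finite dissipation. For $d=2$ it fails for every initial datum, even in $C([0,T];L^2)$, on both the plane and the torus.

## 1. Introduction

We study the unforced Navier–Stokes equations in mild form,
$$u(t)=e^{t\Delta}u_0-\mathcal S(u\otimes u)(t),\qquad \mathcal SF(t)=\int_0^te^{(t-s)\Delta}\,\mathbb P\operatorname{div}F(s)\,ds. \tag{NS}$$
Here $\operatorname{div}u_0=0$ and $\mathbb P$ is the Leray projection. In $L^\infty(0,T;L^d)$, (NS) is equivalent to the distributional formulation [FJR]. We ask whether solutions are unique in this scale-invariant class. For $d\ge4$ they are [LM]. The cases $d=2,3$ are recorded as open in [Z].

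### Previous results

**Dimension three.** Uniqueness in $C([0,T];L^3)$ is due to Furioli, Lemarié-Rieusset and Terraneo [FLT]. Other proofs are in [Me, Mo, LM]. For Leray–Hopf solutions, the bound $u\in L^\infty L^3$ gives uniqueness [KS] and regularity [ESS].

For large solutions outside the energy class, the best results assume time continuity in a critical norm:

- Zhan [Z] assumes continuity on $(0,T]$ in the space $Y_0\subset L^{3,\infty}$ of Section 3, together with an $L^\beta_t$ bound, $\beta>6$.
- May [Ma] assumes $u\in C([0,T];B^{-1}_{\infty,\infty})$, together with an $L^p_t$ bound, $p>2$, in the closure of the Schwartz class in $L^{3,\infty}$.

Uniqueness fails in certain critical Besov spaces [F].

**Dimension two.** Uniqueness holds in the Leray class and in $C([0,T];L^{2,1}(\mathbb T^2))$ [LR2]. Radu [R] treats $L^{2,q}$, $1<q<2$, under an additional $L^\infty$ smoothing assumption. Cheskidov and Luo [CL] proved non-uniqueness in $C([0,T];L^p(\mathbb T^2))$ for $p<2$; their theorem gives no uniform bound on the kinetic energy. The case $C([0,T];L^2)$ is stated as open in [Z, O].

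### New results

Throughout, $0<T<\infty$.

**Theorem A.** *Let $1\le q<\infty$ and let $u_0\in L^{3,q}(\mathbb R^3)$ be divergence free.*

1. *(NS) has at most one solution in $L^\infty(0,T;L^{3,q}(\mathbb R^3))$. In particular, uniqueness holds in $L^\infty(0,T;L^3(\mathbb R^3))$.*
2. *If $q=3$, such a solution is Kato's solution. It belongs to $C([0,T];L^3)$ and is smooth on $\mathbb R^3\times(0,T]$.*

**Theorem B.** *Let $\Omega=\mathbb R^2$ or $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. Let $u_0\in L^2(\Omega)$ be divergence free, and let $v$ be its Leray solution.*

1. *For every $\varepsilon>0$, (NS) has infinitely many solutions $u\in C([0,T];L^2(\Omega))$ with $u(0)=u_0$ and $\sup_t\|u(t)-v(t)\|_2<\varepsilon$.*
2. *Let $\Omega=\mathbb T^2$ and $1<p<2$. Let $\varphi$ be a smooth, divergence-free field with zero spatial mean that vanishes near $t=0$. Then $v+\varphi$ is a limit in $C([0,T];L^p)$ of solutions in $C([0,T];L^2)$ with datum $u_0$.*

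The solutions $u\neq v$ in Theorem B necessarily lie outside $L^2(0,T;H^1)$.

**Remark.** Uniqueness in $C([0,T];L^2(\mathbb T^2))$ is quoted as known in [CL, Theorem 1.1], with attribution to [FLT]. Theorem B shows that this quoted statement is false. The paper [FLT] concerns dimension three, and the argument does not extend to $d=2$. In Meyer's version, for example, one estimates the difference of two solutions in $L^{d,\infty}$, but $L^2\cdot L^{2,\infty}\not\subset L^1_{\rm loc}$. The non-uniqueness theorems of [CL] are unaffected.

### Method

Theorem A starts from the method that Okazaki [O], following [LM], uses for the dissipative SQG equation. Smoothing of the Duhamel term puts the difference of two solutions in an energy space. In the energy estimate the rough solution cancels, so only the comparison solution needs to be well behaved.

For (NS) in dimension three, smoothing puts the difference in $C_tL^2$ but not in $L^2_tH^1$. This is the obstruction described in [O]. We show that the energy argument still works if there are only countably many singular times. We then use that argument, together with Baire's theorem, to prove that there are only countably many.

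For $d=2$ the smoothing estimate into $L^2$ fails by a logarithm. Theorem B exploits this logarithm in a convex integration scheme in the tradition of [DS, BV]. The building block is the Stokes flow driven by a nearly pointlike stress that moves along a Brownian path. If the point is at rest, the mean Reynolds stress of this flow is isotropic. The motion creates a logarithmically large anisotropic part, which cancels a fixed fraction of the driving stress.

## 2. Conventions

We write $(a\otimes b)_{ij}=a_ib_j$ and $(\operatorname{div}F)_i=\partial_jF_{ij}$. The operator $e^{s\Delta}\mathbb P\operatorname{div}$ has symbol
$$m(\xi,s)M=ie^{-s|\xi|^2}\Big(I-\frac{\xi\otimes\xi}{|\xi|^2}\Big)M\xi,\qquad m(0,s)=0.$$
Its kernel on $\mathbb R^d$ satisfies [LR1, Chapter 11]
$$|K_s(x)|\le C(\sqrt s+|x|)^{-d-1},\qquad \|K_s\|_1\le Cs^{-1/2}. \tag{2.1}$$
The $L^1$ bound passes to the torus by periodization. Hence $\mathcal S$ is bounded on $C_tL^p:=C([0,T];L^p)$ for $1\le p<\infty$.

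All data below lie in $L^2+L^4$, and all solutions lie in $L^\infty_t(L^2+L^4)$. The right side of (NS) is then defined for every $t$. We always use this representative of $u$, so that (NS) holds at every time and can be restarted at every time.

## 3. Uniqueness in dimension three

Let $Y=L^{3,\infty}(\mathbb R^3)\subset L^2+L^4$, with norm $\|f\|_Y=\sup_E|E|^{-2/3}\int_E|f|$. Let $Y_0$ be the closure of $Y\cap L^\infty$ in $Y$. It contains $L^{3,q}$ for every $q<\infty$.

Call a mild solution on $[a,b]$ **admissible** if
$$u-e^{(t-a)\Delta}u(a)\in C([a,b];L^2).$$
An admissible solution is continuous into $L^2+L^4$, and hence into $L^2_{\rm loc}$. Its restriction to any closed subinterval is admissible.

We prove the following stronger form of Theorem A(1). It assumes no bound on any critical norm.

**Theorem 3.1.** *Let $u,\tilde u$ be admissible solutions on $[0,T]$ with the same datum. Suppose that $\tilde u(t)\in Y_0$ for every $t$, and that $u(t)\in Y_0$ for all but countably many $t$. Then $u=\tilde u$.*

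### 3.1. Smoothing and local existence

**Lemma 3.2.** *A mild solution in $L^\infty(a,b;Y)$ is admissible.*

*Proof.* Convolution with $K_s$ has norm at most $Cs^{-5/4}$ from $L^1$ to $L^2$, and at most $Cs^{-1/2}$ on $L^2$. By real interpolation,
$$\|K_s*F\|_2\le Cs^{-3/4}\|F\|_{L^{3/2,\infty}}.$$
This family of operators is norm continuous for $s>0$ and integrable at $0$. Since $u\otimes u\in L^\infty_tL^{3/2,\infty}$, the Duhamel term is continuous into $L^2$. ∎

We measure smallness at scales below $r$ by a standard multiplier norm (see [LR1]):
$$\|\phi\|_{H^1_r}^2=\|\nabla\phi\|_2^2+r^{-2}\|\phi\|_2^2,\qquad \|f\|_{X_r}=\sup\{\|f\phi\|_2:\phi\in C_c^\infty,\ \|\phi\|_{H^1_r}\le1\}.$$
We use three properties.

**(a)** For $Z=X_r$ or $Z=Y$, we have $\|k*f\|_Z\le\|k\|_1\|f\|_Z$ and $\|fg\|_Z\le\|f\|_Z\|g\|_\infty$. Both norms are lower semicontinuous under convergence in $L^2_{\rm loc}$. These facts follow from the definitions.

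**(b)** If $f\in Y_0$, then $\|f\|_{X_r}\to0$ as $r\to0$. Indeed, $\|f\|_{X_r}\le r\|f\|_\infty$. Also $\|f\|_{X_r}\le C\|f\|_Y$, by Hölder's inequality in Lorentz spaces and the embedding $\dot H^1\subset L^{6,2}$.

**(c)** For $0<t\le r^2$,
$$\|e^{t\Delta}f\|_\infty\le Ct^{-1/2}\|f\|_{X_r},\qquad \|K_t*f\|_\infty\le Ct^{-1}\|f\|_{X_r}.$$
Testing with a cutoff shows that the mean of $|f|$ over any cube of side $\sqrt t$ is at most $Ct^{-1/2}\|f\|_{X_r}$. Summing over a grid of such cubes, using the decay of the kernels, gives both bounds.

**Lemma 3.3.** *There is an absolute constant $\varepsilon_0\in(0,\frac14]$ with the following property. If $f\in Y$ is divergence free and $\|f\|_{X_r}\le\varepsilon_0$, then there is an admissible solution $v$ on $[0,r^2]$ with $v(0)=f$ and*
$$\|v\|_*:=\sup_{0<t\le r^2}\big(\|v(t)\|_{X_r}+\sqrt t\,\|v(t)\|_\infty\big)\le\tfrac14 .$$

*Proof.* This is Kato's iteration [K]. By (a) and (c), $\|e^{t\Delta}f\|_*\le C\varepsilon_0$. For $Z=X_r$ or $Z=Y$,
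$$\|\mathcal S(v\otimes v')(t)\|_Z\le C\|v\|_*\sup_s\|v'(s)\|_Z\int_0^t(t-s)^{-1/2}s^{-1/2}ds,$$
and the integral equals $\pi$. By (c) and (2.1),
$$\|\mathcal S(v\otimes v')(t)\|_\infty\le C\|v\|_*\|v'\|_*\Big(\int_0^{t/2}\frac{ds}{(t-s)\sqrt s}+\int_{t/2}^t\frac{ds}{s\sqrt{t-s}}\Big)\le \frac{C}{\sqrt t}\|v\|_*\|v'\|_*.$$
For small $\varepsilon_0$, the Picard iterates therefore converge in $\|\cdot\|_*$ to a solution with $\|v\|_*\le C\varepsilon_0\le\frac14$. The estimate with $Z=Y$ bounds the iterates in $L^\infty_tY$ by $2\|f\|_Y$. Thus $v\in L^\infty_tY$, and Lemma 3.2 applies. ∎

### 3.2. Two comparison principles

Let $u$ be admissible on $[0,T]$. Call $t\in(0,T)$ **regular** if $u\in L^\infty(\mathbb R^3\times J)$ for some neighbourhood $J$ of $t$. Let $\Sigma\subset[0,T]$ be the compact set of all other times.

**Lemma 3.4.** *Let $[a,b]\subset[0,T]$ with $b-a\le r^2$. Suppose $u(a)\in Y$ and $\|u(a)\|_{X_r}\le\varepsilon_0$. Let $v$ be the solution of Lemma 3.3 starting from $u(a)$ at time $a$. Then $u=v$ on $[a,b]$ under either of the following conditions:*

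*(i) $\Sigma\cap[a,b]$ is countable;*

*(ii) $\|u(t)\|_{X_r}\le\frac14$ for all $t\in[a,b]$.*

*Proof.* Put $w=u-v$. By admissibility, $w\in C([a,b];L^2)$ and $w(a)=0$. Moreover,
$$w(t)=-\int_a^tK_{t-s}*F(s)\,ds,\qquad F=w\otimes u+v\otimes w. \tag{3.1}$$

(i) Let $J\subset(a,b)$ be a small compact interval around a regular time. Both $u$ and $v$ are bounded on $\mathbb R^3\times J$, so $F\in L^\infty(J;L^2)$. The linear theory of the heat equation gives $w\in L^2(J;H^1)\cap H^1(J;H^{-1})$ and
$$\frac12\frac d{dt}\|w\|_2^2+\|\nabla w\|_2^2=\frac12\int u\cdot\nabla|w|^2+\int v_iw_j\partial_jw_i .$$
The first integral vanishes, because $u$ is bounded and divergence free and $|w|^2\in W^{1,1}$. The second is at most $\|v\|_{X_r}\|w\|_{H^1_r}^2\le\frac14\|w\|^2_{H^1_r}$. Hence the continuous function
$$E(t)=e^{-t/r^2}\|w(t)\|_2^2$$
is nonincreasing near every regular time in $(a,b)$.

Suppose $E(t_1)>0$ for some $t_1$. Choose $y\in(0,E(t_1))$ outside the countable set $E(\Sigma\cap[a,b])$. Let $t_*\in(a,t_1)$ be the last time before $t_1$ at which $E=y$. Then $t_*$ is regular, and $E>y$ on $(t_*,t_1]$. This is a contradiction.

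(ii) Let $H_r^{-1}$ be the dual of $H^1_r$. By the definition of $X_r$,
$$\|F(t)\|_{H^{-1}_r}\le(\|u(t)\|_{X_r}+\|v(t)\|_{X_r})\|w(t)\|_2\le\tfrac12\|w(t)\|_2 .$$
We also have
$$\int_0^{r^2}|m(\xi,s)|\,ds\le\min(|\xi|^{-1},r^2|\xi|)\le\sqrt2\,(|\xi|^2+r^{-2})^{-1/2}.$$
Take the Fourier transform of (3.1), and apply Young's inequality in time and then Plancherel's theorem. This gives
$$\|w\|_{L^2(a,b;L^2)}\le\sqrt2\,\|F\|_{L^2(a,b;H_r^{-1})}\le\tfrac{\sqrt2}{2}\|w\|_{L^2(a,b;L^2)}.$$
The norm is finite, so $w=0$. ∎

### 3.3. The singular times are countable

**Proposition 3.5.** *If $u$ is admissible on $[0,T]$ and $u(t)\in Y_0$ for all but countably many $t$, then $\Sigma$ is countable.*

*Proof.* Suppose not. By the Cantor–Bendixson theorem, there is a nonempty perfect set $P\subset\Sigma$ such that $\Sigma\setminus P$ is countable. Define
$$Z_n=\{t\in[0,T]:\|u(t)\|_Y\le n,\ \|u(t)\|_{X_{1/n}}\le\varepsilon_0\}.$$
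These sets are closed by (a). By (b), they cover $[0,T]$ up to a countable set.

Single points are nowhere dense in $P$. Baire's theorem therefore gives $n$ and an open interval $I$ with
$$\emptyset\ne P\cap I\subset Z_n .$$
Put $r=1/n$, and shrink $I$ around a point of $P$ so that $|I|\le r^2$. Since $P$ is perfect, we can choose $a<c<b$ in $P\cap I$.

We claim that $\|u(t)\|_{X_r}\le\frac14$ for every $t\in[a,b]$. Let $s=\max(P\cap[a,t])$, so that $s\in Z_n$. If $s=t$, the claim is immediate. If $s<t$, then $\Sigma\cap[s,t]\subset\{s\}\cup(\Sigma\setminus P)$ is countable. By Lemma 3.4(i), $u$ agrees on $[s,t]$ with the solution of Lemma 3.3. This proves the claim.

Lemma 3.4(ii) now applies on $[a,b]$. It gives $\|u(t)\|_\infty\le(t-a)^{-1/2}$ for $a<t\le b$. Thus $c$ is regular, which contradicts $c\in P$. ∎

**Proof of Theorem 3.1.** By Proposition 3.5, both solutions have only countably many singular times. Let $t_0$ be maximal such that $u=\tilde u$ on $[0,t_0]$, and suppose $t_0<T$. Since $u(t_0)=\tilde u(t_0)\in Y_0$, there is $r$ with $r^2\le T-t_0$ and $\|u(t_0)\|_{X_r}\le\varepsilon_0$. By Lemma 3.4(i), both solutions equal the same solution $v$ on $[t_0,t_0+r^2]$. This contradicts the maximality of $t_0$. ∎

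**Proof of Theorem A.** A solution in $L^\infty(0,T;L^{3,q})$ is admissible by Lemma 3.2. It is therefore continuous into $L^2_{\rm loc}$. By the Fatou property of $L^{3,q}$, it takes values in $L^{3,q}\subset Y_0$ at every time. Part 1 now follows from Theorem 3.1.

For part 2 we use two published results. For divergence-free $u_0\in L^3$, there is a maximal mild solution $v\in C([0,T^*);L^3)$, which is smooth for $t>0$ [K]. If $\sup_{t<T^*}\|v(t)\|_3<\infty$, then $T^*=\infty$ ([ESS]; see [GKP] for this formulation).

By part 1, $u=v$ on $[0,T]\cap[0,T^*)$. If $T^*\le T$, then $v$ is bounded in $L^3$ on $[0,T^*)$, which is impossible. Hence $T^*>T$. ∎

## 4. Non-uniqueness in dimension two

Let $\mathbb M$ be the space of real symmetric trace-free $2\times2$ matrices, with the operator norm. For $a,b\in\mathbb R^2$ put
$$a\circ b=\tfrac12\big(a\otimes b+b\otimes a-(a\cdot b)I\big)\in\mathbb M .$$
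Then $|a\circ b|=\frac12|a||b|$. Since $\mathbb P$ annihilates gradients, $\mathcal S(u\otimes u)=\mathcal S(u\circ u)$.

Fix $u_0$ and $p\in(1,2)$. A **subsolution** is a pair $u\in C_tL^2$, $R\in C_tL^1(\Omega;\mathbb M)$ such that
$$u=e^{t\Delta}u_0+\mathcal S(R-u\circ u),\qquad R(0)=0. \tag{4.1}$$
Theorem B will follow by iterating the next statement.

**Proposition 4.1.** *There is an absolute constant $\kappa\in(0,1)$ with the following property. Let $\delta,\varepsilon>0$, and let $(u,R)$ be a subsolution with $\|R\|_{C_tL^1}\le\delta$. Then there is a subsolution $(u+w,R')$ with*
$$\|R'\|_{C_tL^1}\le\kappa\delta,\qquad \|w\|^2_{C_tL^2}\le2\delta,\qquad \|w\|_{C_tL^p}\le\varepsilon .$$

### 4.1. The building block

Let $\Gamma$ be a rotated copy of $\mathbb Z^2$. A **profile** is a real scalar, vector or matrix field given by a finite sum
$$F(x,t)=\sum_{k\in\Gamma}F_k(t)e^{ik\cdot x}$$
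with continuous $1$-periodic coefficients. Write $\langle\cdot\rangle$ for the spatial mean, and set
$$\|F\|_{(q)}=\sup_t\langle|F(\cdot,t)|^q\rangle^{1/q}.$$
Call $F$ **balanced** if $\int_0^1\langle F\rangle\,dt=0$.

The time-periodic Stokes flow driven by a matrix profile $F$ is
$$\mathcal TF=\sum_{k\ne0}e^{ik\cdot x}\int_0^\infty m(k,s)F_k(t-s)\,ds .$$
Its coefficients are bounded by $|k|^{-1}\|F\|_{(1)}$. If all frequencies of $F$ satisfy $|k|\le3N$, where $N\ge2$, then
$$\|\mathcal TF\|_{(2)}\le C\sqrt{\log N}\,\|F\|_{(1)},\qquad \|\mathcal TF\|_{(1)}\le C\|F\|_{(1)}. \tag{4.2}$$
The first bound follows from Parseval's identity. For the second, the periodized kernel has $L^1$ norm at most $Cs^{-1/2}$ by (2.1), and at most $Ce^{-s}$ for $s\ge1$ by its Fourier series.

**Lemma 4.2.** *There is an absolute constant $C_0\ge1$ with the following property. Let $A\in\mathbb M$ with $|A|=1$. For all large integers $N$ there are numbers $\mu=\mu_N\to\infty$, scalar profiles $g=g_N$, and vector profiles $U=U_N$, $V=V_N$, all on one lattice $\Gamma$, such that:*

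1. *$g\ge0$, and $\langle g\rangle=1$ at every time.*
2. *The profiles $G=(g-1)A$ and $H=-gA-U\circ U$ are balanced and bounded in $\|\cdot\|_{(1)}$ uniformly in $N$. They satisfy $\mathcal TG=\sqrt\mu\,U$ and $\mathcal TH=\sqrt\mu\,V$.*
3. *$\|U\|_{(2)}^2+\|V\|_{(2)}^2\le C_0$, and $\|U\|_{(1)}+\|V\|_{(1)}\to0$ as $N\to\infty$.*

*Proof.* The statement is invariant under rotations. We may therefore take $A=\operatorname{diag}(-1,1)$ and $\Gamma=\mathbb Z^2$.

*Step 1: the mean stress.* For a $1$-periodic real function $\gamma$, set
$$g(x,t)=\sum_kc_ke^{ik\cdot(x-\gamma(t)e_1)},\qquad c_k=\Big(1-\frac{|k_1|}N\Big)_+\Big(1-\frac{|k_2|}N\Big)_+ .$$
This is a translated product of Fejér kernels, so property 1 holds. Let $W=\mathcal TG$.

With $k^\perp=(-k_2,k_1)$ we have $k^\perp\cdot Ak=2k_1k_2$. Hence, for $k\ne0$,
$$W_k(t)=ic_k\frac{2k_1k_2}{|k|^4}\,z_k(t)\,k^\perp,\qquad z_k(t)=\int_0^\infty|k|^2e^{-s|k|^2}e^{-ik_1\gamma(t-s)}\,ds .$$
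By Parseval's identity,
$$\langle W\otimes W\rangle=\sum_{k\ne0}c_k^2\frac{4k_1^2k_2^2}{|k|^8}|z_k|^2\begin{pmatrix}k_2^2&-k_1k_2\\-k_1k_2&k_1^2\end{pmatrix}.$$
The off-diagonal entries vanish, because $c_k$ and $z_k$ are even in $k_2$. Taking the trace-free part, we obtain
$$\int_0^1\langle W\circ W\rangle\,dt=-\mu(\gamma)A, \tag{4.3}$$
where
$$\mu(\gamma)=\sum_{k\ne0}b_k\int_0^1|z_k|^2dt,\qquad b_k=2c_k^2\frac{k_1^2k_2^2(k_2^2-k_1^2)}{|k|^8},\qquad |b_k|\le|k|^{-2}.$$

*Step 2: the choice of path.* Let $\beta$ be a two-sided Brownian motion with $\mathbb E|\beta(t)-\beta(s)|^2=2|t-s|$. Let $\gamma$ be the periodic extension of $\beta|_{[0,1)}$. Define $\tilde z_k$ like $z_k$, but with $\beta$ in place of $\gamma$. Then
$$\mathbb E|\tilde z_k(t)|^2=\int_0^\infty\!\!\int_0^\infty|k|^4e^{-(s+s')|k|^2}e^{-k_1^2|s-s'|}\,ds\,ds'=\frac{|k|^2}{|k|^2+k_1^2}.$$
For $0\le t<1$ we have $|z_k|,|\tilde z_k|\le1$ and $|z_k-\tilde z_k|\le2e^{-t|k|^2}$. Therefore
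$$\mathbb E\,\mu(\gamma)\ge\sum_{k\ne0}b_k\frac{|k|^2}{|k|^2+k_1^2}-4\sum_{k\ne0}|k|^{-4}.$$
Exchanging $k_1$ and $k_2$ changes the sign of $b_k$. After symmetrization, the first sum equals
$$\sum_{k\ne0}c_k^2\,\frac{k_1^2k_2^2(k_2^2-k_1^2)^2}{|k|^6(|k|^2+k_1^2)(|k|^2+k_2^2)}.$$
Every term is nonnegative. The terms with $0<2k_1\le k_2\le3k_1$ and $k_2\le N/2$ are at least a constant times $|k|^{-2}$. Thus $\mathbb E\,\mu(\gamma)\ge2c\log N$ for large $N$, with an absolute constant $c>0$.

Fix a realization with $\mu(\gamma)\ge2c\log N$. Its mollifications converge to it away from the integers, so their values of $\mu$ converge by dominated convergence. We thus obtain a smooth, deterministic, $1$-periodic path $\gamma_N$ with
$$\mu:=\mu(\gamma_N)\ge c\log N. \tag{4.4}$$

*Step 3: normalization.* Using this path, define in turn
$$U=\mu^{-1/2}W,\qquad H=-gA-U\circ U,\qquad V=\mu^{-1/2}\mathcal TH .$$
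Clearly $G$ is balanced, and $H$ is balanced by (4.3). All frequencies of $G$ and $H$ satisfy $|k|\le3N$.

Since $\|G\|_{(1)}\le2$, (4.2) and (4.4) give $\|U\|_{(2)}\le C$. Hence $\|H\|_{(1)}\le C$, and in the same way $\|V\|_{(2)}\le C$. Finally, (4.2) gives $\|U\|_{(1)}+\|V\|_{(1)}\le C\mu^{-1/2}$. ∎

No estimate below involves derivatives of $\gamma_N$.

### 4.2. Localization

For a profile $F$ and $\lambda\ge1$, write $F^\lambda(x,t)=F(\lambda x,\lambda^2t)$. Let $D=\mathbb R^2$ if $\Omega=\mathbb R^2$, and $D=(0,2\pi)^2$ if $\Omega=\mathbb T^2$. Functions compactly supported in $D$ are regarded as functions on $\Omega$.

Let $\phi\in C_c^\infty(D\times(0,\infty))$. Freezing $\phi$ on each period cell of $F^\lambda$ gives, for every $t$,
$$\Big|\int\phi F^\lambda dx-\langle F(\cdot,\lambda^2t)\rangle\int\phi\,dx\Big|\le C_\phi\lambda^{-1}\|F\|_{(1)}. \tag{4.5}$$

**Lemma 4.3.** *For every balanced matrix profile $F$ and every $\lambda\ge1$,*
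$$\big\|\mathcal S(\phi F^\lambda)-\lambda^{-1}\phi\,(\mathcal TF)^\lambda\big\|_{C_tL^2(\Omega)}\le C_{\phi,T}\,\lambda^{-2}\|F\|_{(1)} .$$
*The constant does not depend on the number of frequencies of $F$.*

*Proof.* Assume $\|F\|_{(1)}\le1$, so that $|F_k|\le1$. Let $\hat\phi$ be the spatial Fourier transform of $\phi$ on $\mathbb R^2$. We use Plancherel's theorem on $\Omega$. On the torus, $\xi$ ranges over $\mathbb Z^2$ and $d\xi$ is counting measure.

We have $m(\lambda k,s)=\lambda m(k,\lambda^2s)$, and $\phi$ vanishes at negative times. The Fourier transform of the difference is therefore $\sum_{k\in\Gamma}I_k$, where
$$I_k=\int_0^\infty\big[m(\xi,s)\hat\phi(\xi-\lambda k,t-s)-m(\lambda k,s)\hat\phi(\xi-\lambda k,t)\big]F_k(\lambda^2(t-s))\,ds .$$

Let $k\ne0$, and put $\zeta=\lambda k$ and $\omega=1+|\xi-\zeta|$. Note that $|\zeta|\ge1$. We claim that
$$|I_k|\le C|\zeta|^{-2}\omega^{-3}. \tag{4.6}$$

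Suppose first that $|\xi-\zeta|\le|\zeta|/2$. Since $|\nabla_\xi m(\xi,s)|\le Ce^{-s|\xi|^2/2}$,
$$|m(\xi,s)-m(\zeta,s)|\,|\hat\phi(\xi-\zeta,t)|\le Ce^{-s|\zeta|^2/8}\omega^{-3}.$$
Since $\phi$ is smooth in time,
$$|m(\xi,s)|\,|\hat\phi(\xi-\zeta,t-s)-\hat\phi(\xi-\zeta,t)|\le C|\zeta|\,s\,e^{-s|\zeta|^2/4}\omega^{-3}.$$
Integrating these two bounds in $s$ gives (4.6).

Suppose next that $|\xi-\zeta|>|\zeta|/2$. Then $|\hat\phi(\xi-\zeta,\cdot)|\le C\omega^{-5}\le C|\zeta|^{-2}\omega^{-3}$. We estimate the two terms of $I_k$ separately; the first vanishes for $s>T$. Since
$$\int_0^T|m(\xi,s)|\,ds\le\sqrt T,\qquad \int_0^\infty|m(\zeta,s)|\,ds\le1,$$
we obtain (4.6) again.

Now $\sum_k(1+|\xi-\lambda k|)^{-3}\le C$, uniformly in $\xi$ and $\lambda\ge1$. By (4.6) and the Cauchy–Schwarz inequality,
$$\int\Big|\sum_{k\ne0}I_k\Big|^2d\xi\le C\sum_{k\ne0}|\lambda k|^{-4}\int(1+|\xi-\lambda k|)^{-3}d\xi\le C\lambda^{-4}.$$

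It remains to treat
$$I_0=\int_0^tm(\xi,t-s)\hat\phi(\xi,s)F_0(\lambda^2s)\,ds .$$
Since $F$ is balanced, $|\int_0^tF_0(\lambda^2s)\,ds|\le\lambda^{-2}$ for all $t$. One integration by parts gives $|I_0|\le C\lambda^{-2}(1+|\xi|)^{-3}$. ∎

### 4.3. Proof of Proposition 4.1

Set
$$\eta=\frac1{2C_0},\qquad \kappa=1-\frac\eta{16},\qquad \sigma=\frac{\eta\delta}{64}.$$

*Step 1: freezing the stress.* Since $R\in C_tL^1$ and $R(0)=0$, there is $\tilde R\in C_c(D\times(0,\infty);\mathbb M)$ with $\|R-\tilde R\|_{C_tL^1}\le\sigma/2$.

We use a staggered grid, as in [DS]. Tile space-time by half-open cubes $Q$ of side $h$, centred at the points
$$\big(hj,\ h(n+j_1/2)\big),\qquad j\in\mathbb Z^2,\ n\in\mathbb Z .$$
Let $M_Q$ be the value of $\tilde R$ at the centre of $Q$, and put $\bar R=\sum_QM_Q\mathbf 1_Q$. Keep only the finitely many cubes with $M_Q\ne0$. For small $h$ they lie in $D\times(0,\infty)$. Choose $\chi_Q\in C_c^\infty(\operatorname{int}Q)$ with $0\le\chi_Q\le1$, equal to $1$ on the concentric cube of side $3h/4$.

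Fix $t$. For one of the two parities of $j_1$, every cube of that parity meeting time $t$ has its central time within $h/4$ of $t$. Each such cube satisfies $\int\chi_Q^2(x,t)\,dx\ge\frac9{16}h^2$. For either parity, the sum of $h^2|M_Q|$ over the cubes meeting time $t$ tends to $\frac12\|\tilde R(t)\|_1$ as $h\to0$. This convergence is uniform in $t$, because $\tilde R$ is uniformly continuous with compact support.

Since $\frac9{32}>\frac14$, we can fix $h$ so that, for all $t\in[0,T]$,
$$\|R(t)-\bar R(t)\|_1\le\sigma,\qquad \sum_Q|M_Q|\int\chi_Q^2(x,t)\,dx\ge\frac14\|\bar R(t)\|_1-\sigma. \tag{4.7}$$
The cubes and cutoffs are now fixed. Below, $o(1)$ refers to $N\to\infty$ and is uniform in $t\in[0,T]$.

*Step 2: one cube.* Write $M_Q=\rho A$ with $\rho=|M_Q|$, and write $\chi=\chi_Q$. Take the profiles of Lemma 4.2 for this $A$. Put $\lambda=(\rho\mu/\eta)^{1/2}$, which tends to infinity with $N$. Define
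$$F_Q=\rho\chi G^\lambda+\eta\rho\chi^2H^\lambda,\qquad w_Q=\sqrt{\eta\rho}\,\big(\chi U^\lambda+\eta\chi^2V^\lambda\big).$$
Since $\rho\lambda^{-1}\sqrt\mu=\sqrt{\eta\rho}$, Lemma 4.3 gives
$$\|\mathcal SF_Q-w_Q\|_{C_tL^2}\to0. \tag{4.8}$$

In the following sum, the terms containing $U\circ U$ cancel exactly:
$$M_Q+F_Q+w_Q\circ w_Q=\rho\big[1-\chi+(\chi-\eta\chi^2)g^\lambda\big]A+2\rho\eta^2\chi^3\,U^\lambda\circ V^\lambda+\rho\eta^3\chi^4\,V^\lambda\circ V^\lambda .$$
The square bracket is nonnegative. Hence
$$|M_Q+F_Q+w_Q\circ w_Q|\le\rho\Big[1-\chi+(\chi-\eta\chi^2)g^\lambda+\eta^2\chi^2\big(|U^\lambda|^2+|V^\lambda|^2\big)\Big].$$
Integrate over the time slice $Q_t$ of $Q$. Using (4.5), $\langle g\rangle=1$ and $\eta C_0=\frac12$, we get
$$\int_{Q_t}|M_Q+F_Q+w_Q\circ w_Q|\,dx\le\rho|Q_t|-\frac\eta2\,\rho\int\chi^2dx+o(1). \tag{4.9}$$
In the same way,
$$\|w_Q(t)\|_2^2\le2\eta C_0\,\rho\int\chi^2dx+o(1)\le\rho|Q_t|+o(1). \tag{4.10}$$
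By (4.5) and Lemma 4.2, we also have $\|w_Q\|_{C_tL^1}\to0$ and $\|F_Q\|_{C_tL^1}=O(1)$.

*Step 3: the new subsolution.* Let $F=\sum_QF_Q$, and define
$$w=\mathcal SF,\qquad R'=R+F+w\circ w+2\,u\circ w .$$
The field $F$ is continuous, $\mathbb M$-valued, and compactly supported in $D\times(0,\infty)$. Thus $w\in C_t(L^1\cap L^2)$, $R'\in C_tL^1$ and $R'(0)=0$. Since
$$R'-(u+w)\circ(u+w)=R-u\circ u+F,$$
the pair $(u+w,R')$ satisfies (4.1).

Let $\bar w=\sum_Qw_Q$; the summands have disjoint supports. By (4.8), $w-\bar w\to0$ in $C_tL^2$. By (4.10),
$$\|w(t)\|_2^2\le\|\bar R(t)\|_1+o(1)\le\delta+\sigma+o(1).$$

The field $\bar w$ is bounded in $C_tL^2$ and tends to zero in $C_tL^1$. The field $w-\bar w$ is bounded in $C_tL^1$ and tends to zero in $C_tL^2$. By interpolation, $w\to0$ in $C_tL^p$.

It follows that $u\circ w\to0$ in $C_tL^1$. To see this, approximate $u$ in $C_tL^2$ by bounded fields with compact support, and use that $w$ is bounded in $C_tL^2$. We also have $w\circ w-\bar w\circ\bar w\to0$ in $C_tL^1$.

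Summing (4.9) over the cubes and using (4.7), we conclude that
$$\begin{aligned}\|R'(t)\|_1&\le\sigma+\|(\bar R+F+\bar w\circ\bar w)(t)\|_1+o(1)\\&\le\Big(1-\frac\eta8\Big)\|\bar R(t)\|_1+2\sigma+o(1)\\&\le\Big(1-\frac\eta8\Big)\delta+3\sigma+o(1).\end{aligned}$$
Since $4\sigma=\eta\delta/16$, all three required estimates hold for large $N$. ∎

### 4.4. Proof of Theorem B

Let $(u,R)$ be a subsolution with $\|R\|_{C_tL^1}\le\delta$, and let $\varepsilon'>0$. Apply Proposition 4.1 repeatedly, with parameters $\kappa^n\delta$ and $2^{-n-1}\varepsilon'$ at step $n\ge0$. This gives subsolutions $(u^{(n)},R^{(n)})$ with $u^{(0)}=u$ and
$$\|R^{(n)}\|_{C_tL^1}\le\kappa^n\delta,\qquad \|u^{(n+1)}-u^{(n)}\|_{C_tL^2}\le\sqrt{2\kappa^n\delta}.$$
Hence $u^{(n)}$ converges in $C_tL^2$ to some $u^*$, and $u^{(n)}\circ u^{(n)}\to u^*\circ u^*$ in $C_tL^1$. Since $\mathcal S$ is bounded on $C_tL^1$, we can pass to the limit in (4.1). Thus $u^*$ solves (NS) with datum $u_0$, and
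$$\|u^*-u\|_{C_tL^2}\le C\sqrt\delta,\qquad \|u^*-u\|_{C_tL^p}\le\varepsilon'. \tag{4.11}$$

The Leray solution $v$ belongs to $C_tL^2$ and solves (NS). Let $\Phi$ be a smooth $\mathbb M$-valued field, compactly supported in space and vanishing near $t=0$. Put $\varphi=\mathcal S\Phi$. For $0<\tau\le1$, the pair
$$u=v+\tau\varphi,\qquad R=\tau\Phi+u\circ u-v\circ v$$
is a subsolution with $\|R\|_{C_tL^1}=O(\tau)$.

For part 1, choose $\Phi$ with $\mathbb P\operatorname{div}\Phi\not\equiv0$ on $[0,T]$, so that $\varphi\ne0$. Take $\varepsilon'=\frac\tau2\|\varphi\|_{C_tL^p}$. By (4.11), the resulting solution $u^*_\tau$ satisfies
$$u^*_\tau\ne v,\qquad \|u^*_\tau-v\|_{C_tL^2}=O(\sqrt\tau).$$
Letting $\tau\to0$ gives infinitely many distinct solutions in every neighbourhood of $v$.

For part 2, given $\varphi$, put $z=\Delta^{-1}(\partial_t\varphi-\Delta\varphi)$ and $\Phi=\nabla z+(\nabla z)^{\mathsf T}$. Then $\Phi$ is $\mathbb M$-valued and $\operatorname{div}\Phi=\partial_t\varphi-\Delta\varphi$, so $\mathcal S\Phi=\varphi$. Take $\tau=1$ and let $\varepsilon'\to0$ in (4.11). ∎

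## References

[BV] T. Buckmaster, V. Vicol, Nonuniqueness of weak solutions to the Navier–Stokes equation, *Ann. of Math.* 189 (2019).

[CL] A. Cheskidov, X. Luo, $L^2$-critical nonuniqueness for the 2D Navier–Stokes equations, *Ann. PDE* 9 (2023); arXiv:2105.12117.

[DS] C. De Lellis, L. Székelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, *Arch. Ration. Mech. Anal.* 195 (2010).

[ESS] L. Escauriaza, G. Seregin, V. Šverák, $L_{3,\infty}$-solutions of Navier–Stokes equations and backward uniqueness, *Russian Math. Surveys* 58 (2003).

[F] M. Fujii, Sharp non-uniqueness for the Navier–Stokes equations in scaling critical spaces, arXiv:2602.19846.

[FJR] E. Fabes, B. Jones, N. Rivière, The initial value problem for the Navier–Stokes equations with data in $L^p$, *Arch. Ration. Mech. Anal.* 45 (1972).

[FLT] G. Furioli, P. G. Lemarié-Rieusset, E. Terraneo, Unicité dans $L^3(\mathbb R^3)$ et d'autres espaces fonctionnels limites pour Navier–Stokes, *Rev. Mat. Iberoam.* 16 (2000).

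[GKP] I. Gallagher, G. Koch, F. Planchon, A profile decomposition approach to the $L^\infty_t(L^3_x)$ Navier–Stokes regularity criterion, *Math. Ann.* 355 (2013).

[K] T. Kato, Strong $L^p$-solutions of the Navier–Stokes equation in $\mathbb R^m$, with applications to weak solutions, *Math. Z.* 187 (1984).

[KS] H. Kozono, H. Sohr, Remark on uniqueness of weak solutions to the Navier–Stokes equations, *Analysis* 16 (1996).

[LM] P.-L. Lions, N. Masmoudi, Uniqueness of mild solutions of the Navier–Stokes system in $L^N$, *Comm. Partial Differential Equations* 26 (2001).

[LR1] P. G. Lemarié-Rieusset, *Recent Developments in the Navier–Stokes Problem*, Chapman & Hall/CRC, 2002.

[LR2] P. G. Lemarié-Rieusset, Highly singular (frequentially sparse) steady solutions for the 2D Navier–Stokes equations on the torus, *J. Funct. Anal.* 288 (2025).

[Ma] R. May, On the uniqueness and the regularity of solutions to the Navier–Stokes in the Lorentz space $L^{3,\infty}(\mathbb R^3)$, arXiv:2609.14688.

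[Me] Y. Meyer, Wavelets, paraproducts and Navier–Stokes equations, in *Current Developments in Mathematics 1996*, International Press.

[Mo] S. Monniaux, Uniqueness of mild solutions of the Navier–Stokes equation and maximal $L^p$-regularity, *C. R. Acad. Sci. Paris* 328 (1999).

[O] T. Okazaki, Uniqueness of the dissipative SQG without time-continuity assumption, arXiv preprint, June 2026.

[R] A. F. Radu, Uniqueness in Lorentz spaces of the 2d Navier–Stokes equation, arXiv:2603.02354.

[Z] Z. Zhan, Uniqueness of mild solutions to the Navier–Stokes equations in weak-type $L^d$ space, arXiv:2402.01174.
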